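\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title[Generic stabilizers and temperedness]{Generic stabilizers and the temperedness of homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the orthogonal representations $V$ of a real reductive Lie algebra $\fh$ that satisfy the temperedness inequality $\rho_\fh\le\rho_V$ of Benoist and Kobayashi. The inequality holds exactly when generic stabilizers are amenable and none of four spin representations occurs as a slice. For complex $\fh$ it holds exactly when the generic stabilizer is abelian, as Benoist and Kobayashi conjectured.

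As a consequence we obtain a geometric test for the temperedness of $L^2(G/H)$, valid for every algebraic subgroup $H$ of a real semisimple algebraic group $G$. When $G$ is complex and $H$ is reductive, we also measure the failure of temperedness. Every finite positive measure on $G$ has the same norm on $L^2(G/H)$ as on $L^2(G/P)$, where the parabolic subgroup $P$ is read off from the generic stabilizer.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the decay of matrix coefficients on homogeneous spaces $G/H$, where $G$ is a real semisimple algebraic group and $H$ is an algebraic subgroup. The representation $L^2(G/H)$ is called tempered if it is weakly contained in $L^2(G)$. Benoist and Kobayashi showed in \cite{BK1} and \cite{BK2} that this happens precisely when $\rho_\fh\le\rho_{\fg/\fh}$. Here $\rho_V(Y)$ is half the sum of the absolute values of the real parts of the eigenvalues of $Y$ on $V$.

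In \cite{BK3} they found a geometric meaning for this inequality. If $G$ and $H$ are complex and reductive, it holds if and only if a generic point of $\fg/\fh$ has abelian stabilizer in $\fh$. One implication is elementary. The other was proved by a case analysis resting on the classifications of Dynkin and \'Elashvili. They conjectured that the ambient group plays no role: for every orthogonal representation $V$ of a complex semisimple Lie algebra $\fh$, one should have $\rho_\fh\le\rho_V$ if and only if the generic stabilizer is abelian. They verified this when $\fh$ is simple and when $V$ has the form $\fg/\fh$. We prove the conjecture in general, for reductive $\fh$, and without any classification.

For real groups, amenability of generic stabilizers is necessary for temperedness but is not sufficient, and the reductive pairs were studied case by case in \cite{BK3}. We show that, for arbitrary orthogonal representations, the whole discrepancy comes from the spin representations of $\mathfrak{so}(n,1)$ for $n=4,6,7,8$. This generality is what allows us to treat non-reductive subgroups $H$. A different geometric criterion for such subgroups was obtained in \cite{BK4} when $G$ is complex.

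When $L^2(G/H)$ is not tempered, one would like to know how far it is from being so. For reductive $H$, the integrability of matrix coefficients is governed by the maximum of $\rho_\fg/\rho_{\fg/\fh}$ on $\fh$; see \cite{BK1} for even exponents and \cite{BL} in general. For spherical varieties, the conjectures of Sakellaridis and Venkatesh \cite{SV} predict that the non-tempered part of the spectrum is controlled by a Levi subgroup $M$ attached to $G/H$, the one studied by Knop \cite{Kn}. The same subgroup constrains the infinitesimal characters that occur \cite{HO}. For complex $G$ and any reductive $H$, spherical or not, we prove the decay of matrix coefficients that $M$ predicts and show that it is sharp. In particular, we find the norm on $L^2(G/H)$ of every orbital measure $m_K*\delta_g*m_K$.

Our method comes from the work of Gupta and Hare \cite{GH} on convolutions of orbital measures. Building on Wright \cite{Wr}, they test whether a generic intersection of centralizers is trivial by counting the roots that do not annihilate a singular element. It suffices to test maximally singular elements, and an induction on the rank leaves a short list of exceptional cases. The difference $\rho_\fh-\rho_V$ is a count of the same kind, in which each root or weight is weighted by its size. We start with an element that violates the inequality and make it more singular until it annihilates a weight. We then pass to the stabilizer of a vector that it fixes. This descent can stop only in rank one.

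Two classical tools are added to this scheme: slices \cite{Lu}, and the choice of a worst element by normalizing with a Euclidean norm, as in Kempf \cite{Ke}.

\subsection{Organization of the paper}

Section two fixes notation and records how $\rho_\fh-\rho_V$ behaves under passage to a slice. In section three we define the type of a complex pair and the notions of eligible and exceptional pairs, and we state the theorems. Section four contains the induction arguments and the upper bound for matrix coefficients. In section five we show that our conditions are necessary and our bounds are sharp. Some numerical data are collected in the appendix.

\section{Set up and preliminary results}

\subsection{Orthogonal pairs}

Lie algebras and their modules are real and finite dimensional. Complex ones are regarded as real, so their multiplicities are doubled.

Let $\fh\subseteq\mathfrak{gl}_d(\R)$ be a subalgebra that is stable under $\theta(X)=-X^t$. Then $\fh$ is reductive, with Cartan decomposition $\fh=\fk\oplus\fp$. Let $V$ be an $\fh$-module with a non-degenerate, invariant, symmetric bilinear form $B$. We call $(\fh,V)$ an \emph{orthogonal pair} if $V$ carries a linear involution $\sigma$ such that $B(v,\sigma w)$ is an inner product and
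\[
\sigma(Xv)=\theta(X)\sigma(v)\qquad(X\in\fh,\ v\in V).
\]
Elements of $\fp$ then act by self-adjoint operators. Every algebraic orthogonal representation of a real reductive group gives such a pair, because a reductive algebraic subgroup of $GL_d(\R)\times O(B)$ is stable under some Cartan involution \cite{Mo}.

A \emph{complex pair} is one of the form $(\fk\oplus i\fk,\,V_0\oplus iV_0)$, where $V_0$ is a Euclidean representation of a compact, connected Lie group $K_H$ with Lie algebra $\fk$. Here $\fp=i\fk$, the involution $\sigma$ is complex conjugation, and $B$ is the real part of the complex bilinear form. Every holomorphic orthogonal representation of a complex reductive group gives a complex pair.

\subsection{The functions $\rho$}

If $Y$ acts on a space $E$ with complex eigenvalues $\lambda_j$, put $\rho_E(Y)=\frac12\sum_j|\operatorname{Re}\lambda_j|$. This is additive in short exact sequences and is unchanged when $E$ is replaced by its dual. For an orthogonal pair we write
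\[
D=D_{\fh,V}=\rho_\fh-\rho_V .
\]
Fix a maximal abelian subspace $\fa\subseteq\fp$, with Weyl group $W$ and closed positive chamber $C$. The value $D(Y)$ depends only on the conjugacy class of the hyperbolic part of $Y$. Hence $D\le0$ on $\fh$ if and only if $D\le0$ on $C$.

Let $\delta$ be the sum of the positive restricted roots, counted with multiplicity. Then $\rho_\fh\ge\delta$ on $\fa$, with equality on $C$. The weights $\mu$ of $\fa$ on $V$, with their multiplicities $m_\mu$, are invariant under $W$ and under $\mu\mapsto-\mu$. Thus
\begin{equation}\label{chi}
\rho_V(Y)=\chi_Y(Y),\qquad\text{where }\ \chi_Y=\sum_{\mu(Y)>0}m_\mu\,\mu .
\end{equation}
The linear form $\chi_Y$ is fixed by every element of $W$ that fixes $Y$. Since $\rho_V$ is convex, $D$ is concave and positively homogeneous on $C$.

\subsection{Stabilizers and slices}

For $v\in V$ let $\fh_v=\{X\in\fh:Xv=0\}$. The \emph{slice} at $v$ is the $\fh_v$-module $N_v=V/\fh v$. The following standard facts will be used throughout.

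\begin{proposition}\label{slice}
Let $(\fh,V)$ be an orthogonal pair and let $v\in V$.
\begin{enumerate}
\item On $\fh_v$ we have $D=\rho_{\fh_v}-\rho_{N_v}$.
\item If $\dim\fh v$ is maximal, then $\fh_v$ acts trivially on $N_v$. Hence $D=\rho_{\fh_v}$ on $\fh_v$.
\item Suppose $\sigma v=\pm v$, and identify $N_v$ with $N=(\fh v)^\perp$. Then $(\fh_v,N)$ is an orthogonal pair. For all small $n\in N$,
\[
\fh_{v+n}=(\fh_v)_n,\qquad N_{v+n}\cong N/\fh_vn,
\]
and the map $(X,n')\mapsto e^X(v+n')$ from $\fh\times N$ to $V$ is a submersion at $(0,n)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Use additivity and the isomorphism $\fh v\cong\fh/\fh_v$.

(2) Let $X\in\fh_v$ and $w\in V$. The dimension of $\fh_{v+tw}$ is constant for small $t$, so there is a smooth curve $X(t)\in\fh_{v+tw}$ with $X(0)=X$. Differentiating $X(t)(v+tw)=0$ gives $Xw=-X'(0)v\in\fh v$.

(3) The algebra $\fh_v$ is $\theta$-stable and the space $\fh v$ is $\sigma$-stable. So $N$ is a complement to $\fh v$ that is stable under $\fh_v$ and $\sigma$, and $(\fh_v,N)$ is an orthogonal pair. Write $\fh=\fh_v\oplus\mathfrak r$. The linear map
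\[
\mathfrak r\oplus N\to V,\qquad (X,n')\mapsto X(v+n)+n',
\]
is bijective for $n=0$, and therefore for small $n$. The remaining claims follow from this, since $X(v+n)=Xn\in N$ for $X\in\fh_v$.
\end{proof}

Multiplying a vector by a non-zero scalar changes neither its stabilizer nor its slice. The restriction to small $n$ in (3) is therefore harmless.

\subsection{Homogeneous spaces and orbital measures}

For a closed subgroup $H$ of $G$, let $\pi_H$ be the representation of $G$ on $L^2(G/H)$, defined with half-densities. If $K$ is a maximal compact subgroup with normalized Haar measure $m_K$, the \emph{orbital measure} of $g\in G$ is $\nu_g=m_K*\delta_g*m_K$.

We will use the following facts about a finite positive measure $m$ on $G$. Recall that weak containment of representations implies the corresponding inequality between the norms of $m$.
\begin{itemize}
\item[(F1)] If $H_1\subseteq H_2$, then $\|\pi_{H_1}(m)\|\le\|\pi_{H_2}(m)\|$. This is Herz's majorization principle \cite{Hz}.
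\item[(F2)] If $H_1$ is normal in $H_2$ and $H_2/H_1$ is amenable, then $\pi_{H_2}$ is weakly contained in $\pi_{H_1}$ \cite[Appendices F and G]{BHV}.
\item[(F3)] If conjugates of $H$ converge to $H_\infty$ in the Chabauty topology, then $\pi_{H_\infty}$ is weakly contained in $\pi_H$. This follows from the continuity of induction \cite{Fe}.
\end{itemize}

\section{Statement of the characterization theorems}

\subsection{Type and eligibility}

\subsubsection{Type of a complex pair}

Given a complex pair, choose $v\in V_0$ on a principal orbit of $K_H$ and put $\fs=\fh_v$. This reductive algebra is unique up to conjugacy. As $V_0$ is Zariski dense in $V$, the dimension of $\fh v$ is maximal. By Prop.~\ref{slice}, all points of $V$ near $v$ have stabilizers conjugate to $\fs$, so $\fs$ is the \emph{generic stabilizer}. The same proposition shows that the slice at any point of $V_0$ is a complex pair with the same generic stabilizer.

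Fix any $K_H$-invariant inner product $\langle\cdot,\cdot\rangle$ on $\fp$. In a maximal abelian subspace of $\fs\cap\fp$, let $\xi$ be the vector that represents the sum of the positive roots of $\fs$, counted with multiplicity. We call $\xi$ the \emph{type} of the pair. It is well defined up to $\Ad(K_H)$, and it vanishes exactly when $\fs$ is abelian. By Prop.~\ref{slice}(2),
\begin{equation}\label{atxi}
D(\xi)=\rho_\fs(\xi)=|\xi|^2 .
\end{equation}

\subsubsection{The parabolic subgroup of a complex homogeneous space}\label{parab}

Let $G$ be a connected, complex, semisimple group and let $H$ be a complex reductive algebraic subgroup. Choose a Cartan involution $\theta$ of $G$ that preserves $H$. Write $\fg=\fk_G\oplus\fp_G$ and let $K$ be the corresponding maximal compact subgroup. Let $B$ be the real part of the Killing form, which we also use as the inner product on $\fp_G$. With $V=\fh^\perp$ and $V_0=V\cap\fp_G$, we obtain a complex pair $(\fh,V)$.

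Choose $Z\in V_0$ on a principal orbit, such that its centralizer $\fm$ in $\fg$ has the least possible dimension. Let $\fn$ and $\bar\fn$ be the sums of the eigenspaces of $\ad Z$ with positive and with negative eigenvalues. We denote by $P$ the parabolic subgroup with Lie algebra $\fm\oplus\fn$, and we put $\fm'=[\fm,\fm]$. The next lemma is well known (cf.\ \cite{Kn}).

\begin{lemma}\label{levi}
The generic stabilizer $\fs=\fh_Z$ satisfies $\fm'\subseteq\fs\subseteq\fm$.
\end{lemma}

\begin{proof}
The argument of Prop.~\ref{slice}(2), applied to centralizers in $\fg$, gives $[\fm,w]\subseteq[\fg,Z]=\fm^\perp$ for $w\in V_0$. By complex linearity the same holds for $w\in V$. Thus $B(V,[\fm,\fm])=0$, which means $\fm'\subseteq\fh$.
\end{proof}

Consequently the type $\xi$ lies in $\fm'$, and it represents the sum of the positive roots of $\fm$ on a maximal abelian subspace $\fa_G\subseteq\fp_G$ containing $Z$ and $\xi$. Let
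\[
\varphi(g)=\langle\pi_P(g)\mathbf 1,\mathbf 1\rangle,
\]
where $\mathbf 1$ is the positive $K$-fixed unit vector of $L^2(G/P)$. This is Harish-Chandra's spherical function with the real parameter $\xi/2$.

\subsubsection{Eligible and exceptional pairs}

A real Lie algebra is \emph{amenable} if it has no subalgebra isomorphic to $\mathfrak{sl}_2(\R)$. For $n=4,6,7,8$ the algebra $\mathfrak{so}(n,1)$ has a unique irreducible real spin module $S_n$. Its dimension is $8$ for $n=4$ and $16$ in the other three cases.

\begin{definition}
An orthogonal pair $(\fh,V)$ is \textbf{eligible} if the vectors with amenable stabilizer are dense in $V$.
\end{definition}

\begin{definition}
An orthogonal pair $(\fh,V)$ is \textbf{exceptional} if, for some $v\in V$, the stabilizer $\fh_v$ has an ideal $\fl\cong\mathfrak{so}(n,1)$ with $n\in\{4,6,7,8\}$, such that the $\fl$-module $N_v$ is the direct sum of $S_n$ and a trivial module.
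\end{definition}

\subsection{Main results}

\begin{theorem}\label{real}
An orthogonal pair $(\fh,V)$ satisfies $\rho_\fh\le\rho_V$ if and only if it is eligible and not exceptional.
\end{theorem}

For complex pairs we have a sharp bound whether or not the inequality holds.

\begin{theorem}\label{complex}
Let $(\fh,V)$ be a complex pair of type $\xi$. Then, for every $Y\in\fp$,
\[
\rho_\fh(Y)-\rho_V(Y)\le\max_{k\in K_H}\langle\Ad(k)\xi,Y\rangle ,
\]
and equality holds at $Y=\xi$.
\end{theorem}

\begin{corollary}[Conjecture of Benoist and Kobayashi]\label{conj}
An orthogonal representation $V$ of a complex reductive group with Lie algebra $\fh$ satisfies $\rho_\fh\le\rho_V$ if and only if its generic stabilizer in $\fh$ is abelian.
\end{corollary}

\begin{proof}
By Theorem \ref{complex} and \eqref{atxi}, both conditions say that $\xi=0$.
\end{proof}

\begin{remark}
Orthogonality cannot be dropped. The module $\C^2$ of $\mathfrak{sl}_2(\C)$ has abelian generic stabilizers and violates the inequality.
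\end{remark}

\begin{corollary}\label{temp}
Let $G$ be a real semisimple algebraic group and let $H$ be any algebraic subgroup. Write $\fh=\fl\oplus\fu$, where $\fu$ is the Lie algebra of the unipotent radical and $\fl$ is that of a Levi factor. Let $\fh^\perp$ be the orthogonal space for the Killing form. Then $L^2(G/H)$ is tempered if and only if the orthogonal pair $(\fl,\fh^\perp/\fu)$ is eligible and not exceptional.

If $G$ and $H$ are complex, this happens if and only if the generic stabilizer of that pair is abelian.
\end{corollary}

\begin{proof}
The main theorem of \cite{BK2} states that $L^2(G/H)$ is tempered if and only if $\rho_\fh\le\rho_{\fg/\fh}$ on $\fh$. The ideal $\fu$ acts trivially on the composition factors of the $\fh$-module $\fg$. So it is enough to test the inequality on $\fl$, and $\fu\subseteq\fh^\perp$.

The Killing form is non-degenerate on $\fl$, so $\fh\cap\fh^\perp=\fu$. Hence $V=\fh^\perp/\fu$ is an orthogonal module. Since $\fh^\perp$ is dual to $\fg/\fh$, on $\fl$ we have
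\[
\rho_\fh-\rho_{\fg/\fh}=(\rho_\fl+\rho_\fu)-(\rho_V+\rho_\fu)=D_{\fl,V}.
\]
Now apply Theorem \ref{real} and Cor.~\ref{conj}.
\end{proof}

\begin{theorem}\label{norm}
Let $G$, $H$ and $P$ be as in \S\ref{parab}. For every finite positive measure $m$ on $G$,
\[
\|\pi_H(m)\|=\|\pi_P(m)\|.
\]
In particular, $\|\pi_H(\nu_g)\|=\varphi(g)$ for all $g\in G$.
\end{theorem}

The second assertion follows from the first because the $K$-fixed vectors in $L^2(G/P)$ form a line. It implies that the spherical function of any spherical representation in the support of $L^2(G/H)$ is bounded in modulus by $\varphi$.

\begin{corollary}\label{exponent}
In the same setting, suppose that $\fs$ is not abelian, and put
\[
\kappa=\max_{0\ne Y\in\fa_G}\langle\xi,Y\rangle/\rho_\fg(Y)\in(0,1].
\]
The infimum of those $p$ for which all matrix coefficients of bounded, compactly supported functions on $G/H$ belong to $L^p(G)$ is $2/(1-\kappa)$.
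\end{corollary}

This is proved at the end of section five, with the convention $2/0=\infty$.

\begin{remark}
When $P$ is a Borel subgroup, Theorem \ref{norm} amounts to the temperedness theorem of \cite{BK3}. We do not obtain a formula for the norms when $H$ is not reductive or $G$ is not complex. In those cases our result is the criterion of Cor.~\ref{temp}.
\end{remark}

We prove the upper bounds first. Both inductions are on $\dim\fh$, and both remove a vector that is fixed by a well chosen element of $\fa$. At each step we may assume that $V$ has no non-zero $\fh$-fixed vectors. Indeed, these vectors form a $\sigma$-stable summand, and discarding it affects neither $D$, the stabilizers, the type, eligibility, nor exceptionality.

\section{Proof of sufficiency}

\subsection{Induction argument for complex pairs}

The function
\[
F(Y)=D(Y)-\tfrac12|Y|^2
\]
on $\fp$ is continuous and $K_H$-invariant, and it tends to $-\infty$ at infinity. So it attains its maximum.

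\begin{proposition}\label{worst}
For a complex pair, every point $Y_0\in\fp$ at which $F$ is maximal is conjugate under $K_H$ to the type $\xi$.
\end{proposition}

\begin{proof}
We use induction on $\dim\fh$, and assume that $V$ has no non-zero $\fh$-fixed vectors.

Case 1: $Y_0$ has a non-zero kernel on $V$.

Since $Y_0\in i\fk$, it annihilates some non-zero $v\in V_0$, and $\fh_v\ne\fh$. Give $\fp\cap\fh_v$ the restricted inner product. By Prop.~\ref{slice}(1), the function $F$ of the slice at $v$ is the restriction of our $F$, so it is maximal at $Y_0$. The slice has the same generic stabilizer, and hence the same type. The induction hypothesis now applies.

Case 2: $Y_0$ is invertible on $V$.

We may assume $Y_0\in C$. Put $\chi=\chi_{Y_0}$ and identify $\fa$ with its dual. No weight vanishes at $Y_0$, so $\rho_V=\chi$ near $Y_0$ in $\fa$. It follows that
\[
(\delta-\chi)(Y)-\tfrac12|Y|^2\le F(Y)
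\]
near $Y_0$, with equality at $Y_0$. The left side therefore has a local maximum at $Y_0$, which gives
\begin{equation}\label{crit}
Y_0=\delta-\chi .
\end{equation}

We claim that $\chi(\alpha^\vee)\le0$ for every simple root $\alpha$ with coroot $\alpha^\vee$. If $\alpha(Y_0)=0$, the reflection in $\alpha$ fixes $Y_0$. It then fixes $\chi$, so $\chi(\alpha^\vee)=0$. If $\alpha(Y_0)>0$, then \eqref{crit} gives $\chi(\alpha^\vee)<\delta(\alpha^\vee)=4$; recall that multiplicities are doubled. So it is enough to show that $\frac12\chi(\alpha^\vee)$ is an even integer.

Count the weights of $V$ with their complex multiplicities. Then $\frac12\chi$ is a sum containing one weight from each pair $\pm\mu$. Modulo $2$, the integer $\frac12\chi(\alpha^\vee)$ is thus the sum of the positive eigenvalues of $\alpha^\vee$ on the complex space $V$. Decompose $V$ under the copy of $\mathfrak{sl}_2(\C)$ attached to $\alpha$. The irreducible summands of odd dimension have only even eigenvalues. Those of even dimension are symplectic, so each occurs with even multiplicity in the orthogonal module $V$. This proves the claim.

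As $\delta$ is a non-negative combination of simple roots, $\langle\chi,\delta\rangle\le0$. By \eqref{chi} and \eqref{crit},
\[
\rho_V(Y_0)=\langle\chi,\delta\rangle-|\chi|^2\le0 .
\]
But $Y_0$ is invertible on $V$ and has real eigenvalues, so $V=0$. Then $\fs=\fh$ and $Y_0=\delta$ is the type. This case also starts the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{complex}]
Conjugate $Y$ and $\xi$, separately, into $C$. Concavity and homogeneity give $D(\xi+tY)\ge D(\xi)+tD(Y)$ for $t>0$. By Prop.~\ref{worst} we have $F(\xi+tY)\le F(\xi)$. Hence
\[
tD(Y)\le t\langle\xi,Y\rangle+\tfrac12t^2|Y|^2 .
\]
Divide by $t$ and let $t\to0$. The statement about equality is \eqref{atxi}.
\end{proof}

\subsection{Reduction to rank one for real pairs}

The parity argument above has no direct analogue for real pairs. We pass instead to a maximally singular element. Put
\[
\Omega=\{Y\in\fa:D(Y)>0\}.
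\]

\begin{lemma}\label{corank}
Let $(\fh,V)$ be an orthogonal pair with $V\ne0$ and $\Omega\neq\emptyset$. Suppose that every element of $\Omega$ is invertible on $V$. Then $\fa'=\fa\cap[\fh,\fh]$ is one dimensional and $\fa'\setminus\{0\}\subseteq\Omega$.
\end{lemma}

\begin{proof}
Choose $Y_0\in\Omega\cap C$ and put $\chi=\chi_{Y_0}$. The set
\[
C'=\{Y\in C:\chi(Y)<\delta(Y)\}
\]
is convex and contains $Y_0$. We first show that \emph{each weight has the same sign at all points of $C'$}. If not, follow a segment in $C'$ from $Y_0$ to the first point $Y$ at which some weight vanishes. By continuity $\rho_V(Y)=\chi(Y)<\delta(Y)$. So $Y$ belongs to $\Omega$ and is not invertible, a contradiction. It follows that $\chi_Y=\chi$ for all $Y\in C'$, and that $C'\subseteq\Omega$.

Next, let $X\in\fa$ be central in $\fh$. After changing its sign we may assume $\chi(X)\le0$. Then $Y_0+tX\in C'$ for all $t\ge0$, so every weight that is positive at $Y_0$ is non-negative at $X$. These values add up to $\chi(X)\le0$, so they are all zero. Thus all weights vanish on the central part of $\fa$, and we may assume $Y_0\in\fa'$.

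The cone $C\cap\fa'$ is generated by the basis $\omega_1,\dots,\omega_r$ dual to the simple roots $\alpha_1,\dots,\alpha_r$. At least one of these vectors, say $\omega_1$, lies in $C'$. Its annihilating roots form a subsystem of co-rank one. Write $\delta=\delta_0+\delta_1$, where $\delta_0$ collects the positive roots that annihilate $\omega_1$.

Both $\delta_1$ and $\chi=\chi_{\omega_1}$ are fixed by the reflections in $\alpha_2,\dots,\alpha_r$. For a $W$-invariant inner product on $\fa'$ we therefore have
\[
\delta_1-\chi=c\,\langle\omega_1,\cdot\rangle
\]
for some constant $c$. Evaluating at $\omega_1$ shows that $c>0$. For $j\ge2$ we have $\langle\omega_1,\omega_j\rangle\ge0$, and so
\[
(\delta-\chi)(\omega_j)\ge\delta_0(\omega_j)\ge\alpha_j(\omega_j)=1 .
\]
Hence every non-zero element of $C\cap\fa'$ lies in $C'$. By $W$-invariance, $\fa'\setminus\{0\}\subseteq\Omega$. So no weight vanishes at a non-zero point of $\fa'$. Since $V\ne0$, this forces $r=1$.
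\end{proof}

\subsection{The base case}

We use the following theorem of Adams (see \cite{ALP}). Write $e=2^{4a+b}e'$, with $e'$ odd and $0\le b\le3$. A linear space of real $e\times e$ matrices whose non-zero members are all invertible has dimension at most $R(e)=8a+2^b$.

\begin{lemma}\label{base}
Let $\fl$ be simple of real rank one and let $V\neq0$ be an orthogonal $\fl$-module. Suppose that a generator $Y$ of $\fa\subseteq\fl$ is invertible on $V$ and that $\rho_V(Y)<\rho_\fl(Y)$. Then $\fl\cong\mathfrak{so}(n,1)$ with $n\in\{4,6,7,8\}$, and $V\cong S_n$.
\end{lemma}

\begin{proof}
Normalize $Y$ by $\alpha(Y)=1$, where $\alpha$ is the indivisible positive root. Every non-zero $X$ in the root space $\fl_\alpha$ belongs to an $\mathfrak{sl}_2$-triple with neutral element $2Y$. As $Y$ is invertible on $V$, the eigenvalues of $2Y$ are odd integers. If $2\alpha$ were a root, then $Y$ would itself be the neutral element of a triple and would have integer eigenvalues. So $2\alpha$ is not a root. Hence $\fl\cong\mathfrak{so}(n,1)$, where $n-1=\dim\fl_\alpha=\rho_\fl(Y)$.

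Let $V_t$ be the $t$-eigenspace of $Y$, and put $e=\dim V_{1/2}\ge1$. Each non-zero $X\in\fl_\alpha$ maps $V_{-1/2}$ bijectively onto $V_{1/2}$, and $B$ puts these two spaces in duality. So $B(Xu,w)$ is a non-degenerate skew form on $V_{-1/2}$. We obtain an $(n-1)$-dimensional space of skew $e\times e$ matrices whose non-zero members are invertible. This property persists when we adjoin the identity matrix, so $n\le R(e)$.

On the other hand, $e/2\le\rho_V(Y)<n-1$. The inequality $R(e)>e/2+1$ holds only for $e=4$ and $e=8$ (see the appendix). Therefore
\[
(e,n)\in\{(4,4),\,(8,6),\,(8,7),\,(8,8)\}.
\]

If $V_{3/2}\ne0$, then $B(X^3u,w)$ is a non-degenerate skew form on $V_{-3/2}$, so $\dim V_{3/2}\ge2$. This gives $\rho_V(Y)\ge e/2+3\ge n-1$, contrary to assumption. Hence the only eigenvalues of $Y$ are $\pm\frac12$, and $\dim V=2e$.

Finally, $Y$ is a coordinate vector in a standard Cartan subalgebra of $\mathfrak{so}(n+1,\C)$. By Weyl symmetry, all weights of $V\otimes\C$ have the form $(\pm\frac12,\dots,\pm\frac12)$. So $V$ is a sum of spin modules, and its dimension shows that $V\cong S_n$.
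\end{proof}

\subsection{Completion of the proof of sufficiency for real pairs}

We show, by induction on $\dim\fh$, that a pair with $\Omega\ne\emptyset$ is either not eligible or exceptional. As before, assume that $V$ has no non-zero $\fh$-fixed vectors.

Case 1: Some $Y\in\Omega$ has a non-zero kernel on $V$.

The kernel is $\sigma$-stable, so it contains some $v\ne0$ with $\sigma v=\pm v$. By Prop.~\ref{slice}, $(\fh_v,N)$ is an orthogonal pair with $\fh_v\ne\fh$ and $D_{\fh_v,N}(Y)>0$. The induction hypothesis applies to it.

If $(\fh_v,N)$ is not eligible, then $N$ contains a non-empty open set of small vectors with non-amenable stabilizers. Prop.~\ref{slice}(3) produces a non-empty open subset of $V$ with the same property, so $(\fh,V)$ is not eligible. If $(\fh_v,N)$ is exceptional at a vector $n$, we can take $n$ to be small. Then $(\fh,V)$ is exceptional at $v+n$.

Case 2: Every element of $\Omega$ is invertible on $V$.

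If $V=0$, then $\rho_\fh\ne0$, so $\fh$ is not amenable and the pair is not eligible. If $V\ne0$, Lemma \ref{corank} shows that $\fh$ has exactly one non-compact simple ideal $\fl$, and that $(\fl,V)$ satisfies the hypotheses of Lemma \ref{base}. So the pair is exceptional at $v=0$. \qed

\subsection{Decay of matrix coefficients}\label{decay}

We return to the setting of \S\ref{parab}. For $Y\in\fp_G$ put
\[
\eta(Y)=\max_{k\in K}\langle\Ad(k)\xi,Y\rangle .
\]
On $\fa_G$ this is the maximum over the Weyl group orbit of $\xi$, by Kostant's convexity theorem. Since $\rho_\fg=\rho_\fh+\rho_V$ on $\fh$, Theorem \ref{complex} says that
\begin{equation}\label{growth}
\rho_\fh\le\tfrac12(\rho_\fg+\eta)\qquad\text{on }\fp .
\end{equation}
We also need the standard lower bound
\begin{equation}\label{sph}
\varphi(e^Y)\ge c\,\exp\tfrac12\bigl(\eta(Y)-\rho_\fg(Y)\bigr)\qquad(Y\in\fa_G),
\end{equation}
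where $c>0$. To obtain it, take $Y$ and the parameter of $\varphi$ to be dominant. Then restrict Harish-Chandra's integral over the opposite maximal unipotent subgroup \cite[Ch.~IV, \S6]{He} to a compact neighbourhood of the identity.

Let $\mathcal A:G\to\overline{\fa_G^+}$ be the Cartan projection. It satisfies
\[
|\mathcal A(g_1gg_2)-\mathcal A(g)|\le|\mathcal A(g_1)|+|\mathcal A(g_2)| .
\]
For dominant $Y$, put $A_R(Y)=\{g:|\mathcal A(g)-Y|\le R\}$. Let $U_R=A_R(0)$ and $E_R=U_RH/H$. Writing $|\cdot|$ for the invariant measure of a set, define
\[
c_R(g)=|gE_R\cap E_R| .
\]
This function is $K$-bi-invariant. Since $A_1(Y)\subseteq Ke^YU_1$, and by the Cartan integration formula, we have
\begin{equation}\label{spread}
c_{R+1}\ge c_R(e^Y)\ \text{ on }A_1(Y),\qquad |A_1(Y)|\asymp e^{\rho_\fg(Y)} .
\end{equation}
The next lemma compares volumes in $G$ and in $H$, in the spirit of \cite{BL}.

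\begin{lemma}\label{coeff}
For each $R$ there is a constant $c'$ such that
\[
c_R(e^Y)\le c'\exp\tfrac12\bigl(\eta(Y)-\rho_\fg(Y)\bigr)\qquad(Y\in\fa_G).
\]
\end{lemma}

\begin{proof}
We may take $Y$ to be dominant. Suppose that $x=uH$ with $u\in U_{R+1}$, that $g\in A_1(Y)$, and that $g^{-1}x\in E_{R+1}$. Then $u^{-1}g$ lies in the set
\[
T=A_{R+2}(Y)\cap HU_{R+1}.
\]
By \eqref{spread} and Fubini's theorem,
\[
c_R(e^Y)\,|A_1(Y)|\le\int_{A_1(Y)}c_{R+1}(g)\,dg\le|E_{R+1}|\,|T| .
\]
Now let $g=hu\in T$, with $h\in H$ and $u\in U_{R+1}$. Every $h'\in h(H\cap U_1)$ lies in $A_{2R+4}(Y)$ and satisfies $g\in h'U_{R+2}$. A second use of Fubini's theorem gives
\[
|T|\,|H\cap U_1|_H\le|U_{R+2}|\,|H\cap A_{2R+4}(Y)|_H ,
\]
where $|\cdot|_H$ is Haar measure on $H$.

By the Cartan integration formula for $H$, the last factor is at most a constant times the integral of $e^{\rho_\fh}$ over $\{Y'\in\fa:e^{Y'}\in A_{2R+4}(Y)\}$. After conjugating $\fa$ into $\fa_G$, we see that this set is covered by a bounded number of balls of radius $2R+4$. The functions $\rho_\fg$ and $\eta$ are Lipschitz and $\Ad(K)$-invariant. So \eqref{growth} bounds the integral by a constant times $\exp\frac12(\rho_\fg(Y)+\eta(Y))$. Dividing by $|A_1(Y)|$ completes the proof.
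\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{norm}]
We use the spectral radius argument of \cite{CHH}. Let $f$ be a bounded function on $G/H$ with compact support. By Lemma \ref{coeff} and \eqref{sph},
\[
|\langle\pi_H(g)f,f\rangle|\le c_f\,\varphi(g)\qquad(g\in G).
\]
Let $\check m$ be the image of $m$ under inversion, and put $Q=\pi_H(\check m*m)=\pi_H(m)^*\pi_H(m)$. Since $m$ is positive,
\[
\langle Q^jf,f\rangle\le c_f\int\varphi\;d(\check m*m)^{*j}\le c_f\,\|\pi_P(m)\|^{2j}\qquad(j\geq 1).
\]
So the spectral measure of $f$ for $Q$ is supported in $[0,\|\pi_P(m)\|^2]$. Such functions $f$ are dense, and hence $\|\pi_H(m)\|\le\|\pi_P(m)\|$.
\end{proof}

\section{Proof of necessity}

\subsection{Eligibility is necessary}

This is the elementary implication, and the argument is that of \cite{BK3}. Suppose $D\le0$. The vectors $v$ for which $\dim\fh v$ is maximal are dense in $V$. For such $v$, Prop.~\ref{slice}(2) gives $\rho_{\fh_v}=0$ on $\fh_v$. The neutral element of a subalgebra $\mathfrak{sl}_2(\R)\subseteq\fh_v$ would have $\rho_{\fh_v}>0$. So $\fh_v$ is amenable and the pair is eligible.

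\subsection{Exceptional pairs violate the inequality}

Let $v$ and $\fl\cong\mathfrak{so}(n,1)$ be as in the definition of an exceptional pair. Normalize $Y\in\fl$ as in Lemma \ref{base}. Its eigenvalues on $S_n$ are $\pm\frac12$, so Prop.~\ref{slice}(1) gives
\[
D(Y)=n-1-\tfrac14\dim S_n>0 .
\]
This completes the proof of Theorem \ref{real}. \qed

\begin{remark}
None of the four exceptions can be omitted. The module $S_4=\mathbb H^{1,1}$ of $\mathfrak{sp}(1,1)$ is orthogonal. So is $S_8$, which restricts to $S_7$ and to $S_6$. Every non-zero hyperbolic element of $\mathfrak{so}(n,1)$ is invertible on $S_n$, so all non-zero vectors have amenable stabilizers. Thus the four pairs $(\mathfrak{so}(n,1),S_n)$ are eligible.
\end{remark}

\subsection{The bounds on matrix coefficients are sharp}

\begin{proof}[Proof of the lower bound in Theorem \ref{norm}]
We contract $H$ along $Z$. For an $\fm'$-module $E$, let $E^\sharp=\fm'E$ be the sum of its non-trivial irreducible submodules. By Lemma \ref{levi}, $\fs^\sharp=\fm^\sharp=\fm'$. Prop.~\ref{slice}(2) gives $V^\sharp\cong(\fh/\fs)^\sharp$. Comparing the decompositions $\fg=\fh\oplus V$ and $\fg=\bar\fn\oplus\fm\oplus\fn$, we find that
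\begin{equation}\label{dims}
\dim\fh^\sharp=\dim\fm'+\dim\fn^\sharp .
\end{equation}

For $X\in\fh$ we have $B([Z,X],\theta X)=B(Z,[X,\theta X])=0$, because $Z$ is orthogonal to $\fh$. The operator $\ad Z$ is self-adjoint for the inner product $-B(\cdot,\theta\,\cdot)$, and it is negative definite on $\bar\fn$. It follows that $\fh\cap(\fm\oplus\bar\fn)\subseteq\fm$. So the projection $\fh^\sharp\to\fn^\sharp$ along $\fm\oplus\bar\fn$ has kernel $\fm'$. By \eqref{dims}, it is onto.

The space of closed subgroups of $G$ is compact. So $e^{tZ}He^{-tZ}$ converges to a closed subgroup $H_\infty$ along some sequence $t\to+\infty$. The Lie algebra of $H_\infty$ contains $\fm'$, which commutes with $Z$.

Let $X\in\fn^\sharp$ be an eigenvector of $\ad Z$, with eigenvalue $a>0$. Choose $X'\in\fm\oplus\bar\fn$ with $X+X'\in\fh$. Then
\[
e^{-ta}\Ad(e^{tZ})(X+X')\to X\qquad(t\to+\infty),
\]
so $\exp(\R X)\subseteq H_\infty$. Hence the Lie algebra of $H_\infty$ contains the subalgebra $\mathfrak i$ generated by $\fm'$ and $\fn^\sharp$.

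The algebra $\fm\oplus\fn$ is spanned by $\fm'$, $\fn^\sharp$ and the centralizer of $\fm'$ in it. This centralizer normalizes both $\fm'$ and $\fn^\sharp$. So $\mathfrak i$ is an ideal of $\fm\oplus\fn$, and the quotient is solvable. Let $I$ be the closure of the connected subgroup with Lie algebra $\mathfrak i$. Then $I\subseteq H_\infty$, the group $I$ is normal in the connected group $P$, and $P/I$ is solvable. Applying (F2), (F1) and (F3) in turn gives
\[
\|\pi_P(m)\|\le\|\pi_I(m)\|\le\|\pi_{H_\infty}(m)\|\le\|\pi_H(m)\| .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{exponent}]
By Weyl invariance, $\eta\le\kappa\rho_\fg$. Lemma \ref{coeff} then bounds $c_R(e^Y)$ by a constant times $\exp(-\frac12(1-\kappa)\rho_\fg(Y))$. The Haar density of $G$ in Cartan coordinates is at most a constant times $e^{\rho_\fg}$. So $c_R\in L^p(G)$ whenever $p>2/(1-\kappa)$, and the functions $c_R$ dominate all the coefficients in question.

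Conversely, let $Y_1\in\fa_G$ attain the maximum that defines $\kappa$. Let $w$ be the longest element of the Weyl group of $\fm$, so that $w\xi=-\xi$. The vector $Y=\frac12(Y_1-wY_1)$ lies in $\fm'\subseteq\fs$. It satisfies $\langle\xi,Y\rangle=\langle\xi,Y_1\rangle>0$, and $\rho_\fg(Y)\le\rho_\fg(Y_1)$ by convexity. By Prop.~\ref{slice}(2),
\[
D(Y)=\rho_\fs(Y)\ge\langle\xi,Y\rangle\ge\kappa\rho_\fg(Y).
\]
Equivalently, $\rho_V(Y)\le\frac12(1-\kappa)\rho_\fg(Y)$.

The map $X\mapsto\exp(X)H$ from $V$ to $G/H$ is $H$-equivariant and is a diffeomorphism near $0$. Taking a small box in the eigencoordinates of $Y$, we see that $c_1(e^{tY})\ge c\,e^{-t\rho_V(Y)}$ for some $c>0$ and all $t>0$. By \eqref{spread}, applied to the dominant conjugate of $tY$,
\[
\int_G c_2(g)^p\,dg\ge c''\exp\bigl(t\rho_\fg(Y)-tp\,\rho_V(Y)\bigr)
\]
with $c''>0$ independent of $t$. If $p<2/(1-\kappa)$, the right side is unbounded as $t\to\infty$. So the matrix coefficient $c_2$ is not in $L^p(G)$.
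\end{proof}

\section{Appendix}

We first justify the claim about $R(e)$ made in Lemma \ref{base}. Write $e=2^ce'$ with $e'$ odd. Then $R(e)\le2^c$ and $R(e)\le2c+2$. So the inequality $R(e)>e/2+1$ requires $e'=1$ and $c\le4$. The remaining values are as follows.
\[
\begin{array}{c|ccccc}
e&1&2&4&8&16\\ \hline
R(e)&1&2&4&8&9\\
e/2+1&3/2&2&3&5&9
\end{array}
\]

The next chart lists the four exceptional slices, with $Y$ normalized as in Lemma \ref{base}.
\[
\begin{array}{c|ccc}
\fl&\dim S_n&\rho_\fl(Y)&\rho_{S_n}(Y)\\ \hline
\mathfrak{so}(4,1)&8&3&2\\
\mathfrak{so}(6,1)&16&5&4\\
\mathfrak{so}(7,1)&16&6&4\\
\mathfrak{so}(8,1)&16&7&4
\end{array}
\]

Finally, $\eta$ and $\rho_\fg$ are both linear on the positive chamber of $\fa_G$. So the constant $\kappa$ of Cor.~\ref{exponent} is the largest value of $\eta/\rho_\fg$ at a fundamental coweight. Two families of complex symmetric spaces illustrate the formula.
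\[
\begin{array}{c|ccc}
G/H&\fm'&\kappa&2/(1-\kappa)\\ \hline
SL_{a+b}/S(GL_a\times GL_b),\ a\ge b+2\geq 3&\mathfrak{sl}_{a-b}&\frac{a-b-1}{a+b-1}&\frac{a+b-1}{b}\\[4pt]
SL_{2n}/Sp_{2n},\ n\ge2&(\mathfrak{sl}_2)^n&\frac1n&\frac{2n}{n-1}
\end{array}
\]

\end{document}
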